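\documentclass[11pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\oo{\mathfrak{o}}
\def\Oa{\mathcal{O}}

\title[Zeros of systems of $p$-adic quadratic forms]{Polynomial maps and zeros of systems of $p$-adic quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a $p$-adic field $K$, let $\beta(r;K)$ be the largest number of variables in which $r$ quadratic forms over $K$ can have only the trivial common zero. Artin's conjecture predicts that $\beta(r;K)=4r$, whereas the upper bounds available for a fixed field are quadratic in $r$.

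By viewing the system as a polynomial map between profinite groups, we prove that $\beta(r;K)\le 18r$ when $p=2$, and that $\beta(r;K)\le 4r+40r\log_q(5r)$ when the residue field has odd order $q$. Thus $\beta(r;K)=r^{1+o(1)}$ for every $p$-adic field, and for dyadic fields the conjecture holds up to an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$p$-adic field} is a finite extension $K$ of $\Q_p$; we write $q$ for the order of its residue field. For $r\ge 1$, let $\beta(r;K)$ be the largest $n$ for which there are quadratic forms $Q_1,\dots,Q_r$ in $n$ variables over $K$ such that
\[ Q_1(x)=\dots=Q_r(x)=0 \]
has no solution in $K^n$ other than $x=0$. Taking $r$ copies of an anisotropic quaternary form in disjoint variables shows that $\beta(r;K)\ge 4r$.

\emph{Artin's conjecture} on $p$-adic forms predicts that $\beta(r;K)=4r$. The conjecture fails in higher degree \cite{Terjanian}, but for systems of quadratic forms it is open. It is classical for $r=1$, and it is due to Demyanov for $r=2$, see \cite{BLM}. For fixed $r$, Ax and Kochen \cite{AK} proved it over $\Q_p$ for all large $p$, and Heath-Brown \cite{HB} proved it whenever $q\ge(2r)^r$.

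Much less is known when the field is fixed and $r$ grows. The inductive method of Leep \cite{Leep}, as refined by Martin \cite{Martin}, gives
\[ \beta(r;K)\le 2r^2+2 \, , \]
and subsequent improvements concern the lower order terms; we refer to the survey \cite{ICM}. To our knowledge, no bound $o(r^2)$ has been obtained for any $p$-adic field, so that even the exponent of growth of $\beta(r;K)$ has been undetermined. Bounds of order $r\log r$ are known for \emph{diagonal} forms \cite{LPW}.

\medskip

We determine this exponent for all fields, and the order of growth for the dyadic ones:

\begin{theorem}\label{thm: main}
Let $K$ be a $p$-adic field with residue field of order $q$, and let $r\ge1$.
\begin{itemize}
\item[\textup{(i)}] If $p=2$, then $\beta(r;K)\le 18r$.
\item[\textup{(ii)}] If $p$ is odd, then $\beta(r;K)\le 4r+40r\log_q(5r)$.
\end{itemize}
\end{theorem}

For odd $p$ the bound is linear as soon as $q\ge r^{\varepsilon}$, and it is $(4+o(1))r$ when $\log q/\log r\to\infty$. We do not reach the conjectured value $4r$ for a fixed field, and we do not know how to remove the logarithm in (ii); see Example~\ref{ex: log}.

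We adopt the language of Zozaya \cite{Zozaya}, who studies word maps on profinite groups as polynomial maps in the sense of Passi \cite{Passi}. A map $f\colon G\to A$ between abelian groups is \emph{polynomial of degree at most $d$} if its $d$-fold differences $\Delta_{h_1}\cdots\Delta_{h_d}f$ are constant, where $\Delta_hf(x)=f(x+h)-f(x)$. Zozaya shows that a continuous polynomial map between profinite groups has finitely many or at least continuum many values \cite[Proposition~4.1]{Zozaya}. His proof has two steps: one passes to an open subgroup on a coset of which the map is constant, and then one transports information to all the other cosets by means of the top-order differences.

Two steps of our argument resemble these. In Proposition~\ref{prop: measure} we choose an open subgroup that optimally balances its index against the size of the group in which the map takes its values. In Theorem~\ref{thm: two} a single non-zero top-order difference produces a non-singular zero in every coset of a small subgroup. The outcome is a lower bound for fibres. To state it, put
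\begin{equation}\label{eq: constant}
C(2,r)=9\, ,\qquad\text{and}\qquad C(q,r)=2+20\log_q(5r)\quad\text{for odd } q\, .
\end{equation}

\begin{theorem}\label{thm: fibres}
Let $G$ be a profinite abelian group, let $A$ be a finite abelian $p$-group generated by $r\ge 1$ elements, and let $f\colon G\to A$ be a continuous polynomial map of degree at most $2$. Then every non-empty fibre of $f$ has Haar measure at least $|A|^{-1-C(p,r)}$.
\end{theorem}

This is an analogue of Warning's second theorem. In contrast with the Chevalley--Warning theorems for abelian groups in \cite{AM}, the power of $|A|$ does not depend on the exponent of $A$, which is what allows a passage to the $p$-adic limit.

\medskip

Rydin Myerson \cite{RM} proved that a smooth complete intersection of $r$ quadrics in $\PP^{n-1}_{\Q}$ satisfies the Hasse principle when $n\ge 9r$. The bounds of \cite{Leep, Martin} guarantee the $p$-adic conditions only when $n$ is of order $r^2$. Theorem~\ref{thm: main} gives the following.

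\begin{corollary}\label{cor: rational}
Let $X\subseteq\PP^{n-1}_{\Q}$ be a smooth complete intersection of $r$ quadrics, where $n>4r+40r\log_3(5r)$. If $X$ has a real point, then it has a rational point.
\end{corollary}

\subsection{Reader's guide}
Section~\ref{sec: stable} introduces stable systems over finite fields and bounds the dimension of their loci of small rank. We then show that a sufficiently stable system has many non-singular zeros: over fields of odd order in Section~\ref{sec: odd}, and over $\F_2$ in Section~\ref{sec: two}. These two sections are independent of each other. In Section~\ref{sec: polynomial} we pass to polynomial maps on profinite groups and prove Theorem~\ref{thm: fibres}. Theorem~\ref{thm: main} and its corollary are deduced in Section~\ref{sec: final}.

\section{Stable systems}\label{sec: stable}

Let $k=\F_q$, with algebraic closure $\bar k$; a bar will also denote extension of scalars to $\bar k$. A \emph{system} over $k$ consists of vector spaces $V$ and $\Lambda$, of finite dimensions $n$ and $s\ge 1$, and a linear map $\lambda\mapsto Q_\lambda$ from $\Lambda$ to the quadratic forms on $V$. The associated bilinear forms are
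\[ B_\lambda(x,y)=Q_\lambda(x+y)-Q_\lambda(x)-Q_\lambda(y)\, . \]
For a subspace $W$, we write $\rk_W(\lambda)$ for the rank of $B_\lambda$ on $W$, and $\rk(\lambda)$ when $W$ is the whole space. A \emph{zero} of the system is a vector $x\in V$ with $Q_\lambda(x)=0$ for all $\lambda$. It is \emph{non-singular} if $B_\lambda(x,\cdot)\ne0$ for all non-zero $\lambda\in\Lambda$.

Let $C>0$. We say that $Q$ is \emph{$C$-stable} if
\begin{equation}\label{eq: stable}
\codim U\ge C\dim X
\end{equation}
whenever $X\le\Lambda$ and $U\le V$ are subspaces such that $Q_\lambda$ vanishes on $U$ for all $\lambda\in X$. Similarly, $B$ is \emph{$C$-stable} if \eqref{eq: stable} holds whenever $B_\lambda(U,U)=0$ for all $\lambda\in X$. For odd $q$ the two notions agree. A condition of this kind is also what the minimisation procedure in \cite{HB} produces.

\subsection{Extension of scalars}

Stability survives over $\bar k$, at the cost of a factor $2$. The proof is an instance of Kempf's uniqueness argument \cite{Kempf}, which was applied to ranks of tensors by Derksen \cite{Derksen}.

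\begin{lemma}\label{lem: descent}
If $B$ is $C$-stable, then $\bar B$ is $C/2$-stable.
\end{lemma}

\begin{proof}
By a \emph{weighting} we mean bases $(\lambda_i)$ of $\bar\Lambda$ and $(e_j)$ of $\bar V$, together with real numbers $a_i,b_j\ge0$, such that
\begin{equation}\label{eq: weighting}
B_{\lambda_i}(e_j,e_l)\ne0\quad\Longrightarrow\quad a_i\le b_j+b_l\, .
\end{equation}
A weighting defines the filtrations
\[ X_t=\langle\lambda_i\mid a_i>t\rangle\, ,\qquad U_t=\langle e_j\mid b_j\le t\rangle\qquad (t\ge0)\, . \]
Condition \eqref{eq: weighting} says precisely that $B_\lambda(U_t,U_{t'})=0$ for all $t,t'\ge 0$ and $\lambda\in X_{t+t'}$. Hence it depends only on the filtrations, and so does the number
\[ \Phi=\frac C2\sum_i a_i-\sum_j b_j-\sum_i a_i^2-\sum_j b_j^2\, . \]

Suppose that $X\le\bar\Lambda$ and $U\le\bar V$ violate $C/2$-stability. Choose bases that extend bases of $X$ and $U$. Give weight $\varepsilon$ to the $\lambda_i$ in $X$ and to the $e_j$ outside $U$, and weight $0$ to the other vectors. This is a weighting, and $\Phi>0$ for small $\varepsilon>0$.

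The vectors $(a,b)$ that occur in weightings form a finite union of closed cones, one for each pattern of non-zero values $B_{\lambda_i}(e_j,e_l)$. Since $\Phi\to-\infty$ at infinity, $\Phi$ attains its maximum, which is positive. Any two filtrations of a finite-dimensional space admit a common adapted basis, so two maximising pairs of filtrations come from weightings on the same bases. The average of these is again a weighting, and $\Phi$ is strictly concave, so they coincide.

The maximising filtrations are therefore invariant under the Galois group, and so they are defined over $k$. As $B_\lambda(U_t,U_t)=0$ for $\lambda\in X_{2t}$, stability gives $\codim U_t\ge C\dim X_{2t}$. Integrating over $t\ge0$, we obtain $\sum_j b_j\ge\frac C2\sum_i a_i$. Thus $\Phi\le0$, a contradiction.
\end{proof}

\subsection{Forms of small rank}

Next we bound the loci of small rank through their tangent spaces; compare with \cite{HB}.

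\begin{lemma}\label{lem: dimension}
Suppose that $B$ is $C$-stable. Let $W\le\bar V$ have codimension $m$, and let $Z\subseteq\bar\Lambda$ be an irreducible closed subvariety on which $\rk_W\le R$.
\begin{itemize}
\item[\textup{(i)}] We have $\dim Z\le 2(m+R)/C$.
\item[\textup{(ii)}] If $W$ is defined over $k$, and $Z$ contains a point $\lambda_0\in\Lambda$ with $\rk_W(\lambda_0)=R$, then $\dim Z\le(m+R)/C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho\le R$ be the maximum of $\rk_W$ on $Z$, attained at $\lambda_0$; in case (ii) we take the given point. Let $U$ be the radical of $B_{\lambda_0}$ on $W$, which has codimension $m+\rho$ in $\bar V$, and put
\[ X=\{\mu\in\bar\Lambda\mid B_\mu(U,U)=0\}\, . \]
Choose a basis $w_1,\dots,w_\rho$ of a complement of $U$ in $W$. For $u,u'\in U$, consider the determinant of the matrix of $B_\lambda$ with rows indexed by $w_1,\dots,w_\rho,u$ and columns indexed by $w_1,\dots,w_\rho,u'$. As a function of $\lambda$ it vanishes on $Z$, and its differential at $\lambda_0$ is a non-zero scalar times $\mu\mapsto B_\mu(u,u')$. Hence the Zariski tangent space of $Z$ at $\lambda_0$ lies in $X$, and $\dim Z\le\dim X$.

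Now (i) follows from Lemma~\ref{lem: descent}. In case (ii), both $U$ and $X$ are defined over $k$, so that \eqref{eq: stable} applies directly.
\end{proof}

\section{Fields of odd order}\label{sec: odd}

In this section we count zeros with Gauss sums, following the scheme of \cite{HB}. The new ingredient is a bound for the number of forms of a given rank in which $s$ does not appear in the exponent.

\subsection{Counting forms of a given rank}

We use B\'ezout's theorem with multiplicities. For an irreducible closed subvariety $Z$ of affine space over $\bar k$, let $\deg Z$ be the degree of its projective closure, and let $\mult_\lambda Z$ be its Hilbert--Samuel multiplicity at $\lambda$, taken to be $0$ if $\lambda\notin Z$. Let $P$ be a polynomial that does not vanish identically on $Z$, and let $\sum_l n_lZ_l$ be the cycle that it cuts out on $Z$. Each $Z_l$ has dimension $\dim Z-1$, and if $P$ vanishes to order at least $\nu\ge 1$ at $\lambda$, then
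\begin{equation}\label{eq: bezout}
\sum_l n_l\deg Z_l\le\deg P\cdot\deg Z\, ,\qquad \sum_l n_l\mult_\lambda Z_l\ge\nu\mult_\lambda Z\, ;
\end{equation}
see \cite[Chapter~I, Theorem~7.7]{Hartshorne} and \cite[Theorems~14.7 and~14.9]{Matsumura}.

The next result is a version for matrix rank of the counting bound for words of small weight in a linear code from \cite{KPS}, which goes back to Karger's bound for cuts in graphs. Intersections with minors take the place of the random contractions used there.

\begin{proposition}\label{prop: counting}
Suppose that $B$ is $C$-stable, where $C\ge2$. Let $W\le V$ have codimension $m$, let $R\ge0$ be an integer, and assume that $u=(m+R)/C\ge1$. Then
\[ \#\{\lambda\in\Lambda\mid\rk_W(\lambda)=R\}\le(4C^2s^5q)^u\, . \]
\end{proposition}

\begin{proof}
Call this set $S$. Since $|S|\le q^s$, we may assume that $u<s$. Put $j=\lceil2u\rceil$, and for $i\ge1$ define
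\[ c_i=\begin{cases} q & \text{if } i\le u,\\ R+1 & \text{if } u<i\le j,\\ i/(i-j) & \text{if } i>j. \end{cases} \]
We claim that every irreducible closed subvariety $Z\subseteq\bar\Lambda$ of dimension $i$ satisfies
\begin{equation}\label{eq: claim}
\sum_{\lambda\in S}\mult_\lambda Z\le c_1\cdots c_i\,\deg Z\, .
\end{equation}
We argue by induction on $i$, the case $i=0$ being clear. Let $i\ge1$, and assume, as we may, that $Z$ meets $S$. By \eqref{eq: bezout}, it suffices to find an integer $\nu\ge1$ and a polynomial $P$ of degree at most $c_i\nu$, which vanishes to order at least $\nu$ at every point of $S$ and does not vanish identically on $Z$.

If $i\le u$, choose a coordinate $T$ on $\Lambda$ that is not constant on $Z$, and take $P=T^q-T$ and $\nu=1$.

If $u<i\le j$, then by Lemma~\ref{lem: dimension}(ii) some minor $P$ of size $R+1$ of $B_\lambda|_W$ does not vanish identically on $Z$. Again we take $\nu=1$.

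If $i>j$, let $\rho$ be the maximum of $\rk_W$ on $Z$, and let $P$ be a minor of size $\rho$ that does not vanish identically on $Z$. By Lemma~\ref{lem: dimension}(i),
\[ \nu:=\rho-R\ge\frac{Ci}2-m-R=\frac C2(i-2u)>0\, . \]
A square matrix of size $\rho$ with polynomial entries has corank at least $\nu$ at a point where its rank is at most $R$, and so its determinant vanishes there to order at least $\nu$. This applies to $P$ at every point of $S$. Since $R\le Cu$, we also have
\[ \frac{\deg P}{\nu}=1+\frac R\nu\le1+\frac{2u}{i-2u}\le\frac i{i-j}\, , \]
and the claim follows.

Finally, apply \eqref{eq: claim} to $Z=\bar\Lambda$. There are at most $2u$ integers in $(u,j]$, and $R+1\le2Cs$. The product of the $c_i$ with $j<i\le s$ is $\binom sj$ if $j<s$, and is empty otherwise; in both cases it is at most $s^{3u}$. Therefore $|S|\le q^u(2Cs)^{2u}s^{3u}$.
\end{proof}

\subsection{Non-singular zeros}

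\begin{theorem}\label{thm: odd}
Let $q$ be odd, let $1\le s\le r$, and let $C=C(q,r)$. If $Q$ is $C$-stable, then it has at least $\frac12q^{n-s}$ non-singular zeros.
\end{theorem}

\begin{proof}
Write $C=2+2t$, so that $q^{t/2}=(5r)^5$. The function $(1+t)^33^{-t/2}$ attains its maximum on $t\ge0$ at $1+t=6/\ln3$, and this maximum is less than $15$. Hence
\[ 24C^3s^5\le 2880\,r^5\,3^{t/2}\le q^{t}\, . \]
Put $L=4C^2s^5q$ and $\theta=L^{1/C}q^{-1/2}$. Then $\theta^C=4C^2s^5q^{-t}\le1/(6C)$. In particular $\theta\le e^{-1/C}\le1-1/(2C)$, and
\[ \eta:=\frac{\theta^C}{1-\theta}\le\frac13\, . \]

Let $\psi$ be a non-trivial additive character of $k$. The number of zeros in a subspace $W\le V$ is
\begin{equation}\label{eq: gauss}
q^{-s}\sum_{\lambda\in\Lambda}\sum_{x\in W}\psi(Q_\lambda(x))\, ,
\end{equation}
and the inner sum has absolute value $|W|\,q^{-\rk_W(\lambda)/2}$. By stability, every non-zero $\lambda$ has $\rk(\lambda)\ge C$. Taking $W=V$ and using Proposition~\ref{prop: counting}, we find that the total number of zeros is at least
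\[ q^{n-s}\Big(1-\sum_{R\ge C}L^{R/C}q^{-R/2}\Big)\ge q^{n-s}(1-\eta)\, . \]

A singular zero lies in the radical $W$ of $B_\lambda$ for some $\lambda\ne0$. If $\rk(\lambda)=m\ge C$, then by \eqref{eq: gauss} and Proposition~\ref{prop: counting} the number of zeros in $W$ is at most
\[ q^{n-m-s}\sum_{R\ge0}L^{(m+R)/C}q^{-R/2}=q^{n-s}\,\frac{L^{m/C}q^{-m}}{1-\theta}\, . \]
At most $L^{m/C}$ elements $\lambda$ have rank $m$. So the number of singular zeros is at most
\[ q^{n-s}\sum_{m\ge C}\frac{\theta^{2m}}{1-\theta}\le q^{n-s}\eta^2\, . \]
Since $1-\eta-\eta^2\ge5/9$, the result follows.
\end{proof}

The logarithm in \eqref{eq: constant} comes from the power of $s$ in Proposition~\ref{prop: counting}, which cannot be omitted:

\begin{example}\label{ex: log}
Let $C$ be an integer, and take $s$ non-degenerate forms in disjoint sets of $2C$ variables. A subspace $X\le\Lambda$ of dimension $d$ contains a combination that involves at least $d$ of these forms. This combination has rank at least $2Cd$, so it can only vanish on a subspace of codimension at least $Cd$. Thus the system is $C$-stable, but it contains at least $\binom sd$ forms of rank $2Cd$.
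\end{example}

\section{The field with two elements}\label{sec: two}

Over $\F_2$ we can avoid the logarithm. We construct a polynomial map that is supported on the non-singular zeros, and we show that one of its top-order differences does not vanish.

\subsection{Products in an exterior algebra}

Let $E$ be a finite-dimensional vector space over an algebraically closed field $F$ of characteristic $2$. The exterior algebra $\bigwedge E$ is commutative, and its homogeneous elements of positive degree have square zero. The \emph{rank} of $\omega\in\bigwedge^2E$ is the rank of its alternating matrix of coefficients.

The proof of the following lemma applies a technique of Gruson, Lazarsfeld and Peskine \cite{GLP}, for complexes whose homology has small support, to the Bernstein--Gelfand--Gelfand complex \cite{BGG}.

\begin{lemma}\label{lem: exterior}
Let $\omega_1,\dots,\omega_t\in\bigwedge^2E$, where $t\ge1$, and write $\omega_\gamma=\sum_i\gamma_i\omega_i$ for $\gamma\in F^t$. Suppose that
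\[ \dim\{\gamma\in F^t\mid\rk\omega_\gamma\le4j\}\le j \]
for every integer $j\ge0$. Then $\omega_1\cdots\omega_t\ne0$.
\end{lemma}

\begin{proof}
Put $N^j=\bigwedge^{2j}E$. Multiplication by $\omega_\gamma$ makes $N^\bullet$ a complex, and we first locate its homology. If $\omega_\gamma$ has rank $2\rho$, then $\omega_\gamma=e_1f_1+\dots+e_\rho f_\rho$, where the $e_a$ and $f_a$ are part of a basis of $E$. The homology of multiplication by $e_af_a$ on $\bigwedge\langle e_a,f_a\rangle$ is $\langle e_a,f_a\rangle$, which lies in degree $1$. By the K\"unneth formula, the homology of $\omega_\gamma$ on $\bigwedge E$ lies in degrees at least $\rho$. Hence $N^\bullet$ is exact at $N^j$ whenever $\rk\omega_\gamma>4j$.

Letting $\gamma$ vary and dualising, we obtain a bounded complex $\mathcal N$ of vector bundles on $\PP^{t-1}$,
\[ \cdots\longrightarrow(N^2)^*\otimes\Oa(-2)\longrightarrow(N^1)^*\otimes\Oa(-1)\longrightarrow\Oa\longrightarrow0\, , \]
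whose $j$-th term we place in cohomological degree $-j$. Let $\mathcal H_j$ be its homology sheaf at that term. It vanishes at every point where the complex of fibres is exact at that term. By hypothesis, therefore, its support has dimension less than $j$, and is empty for $j=0$. Thus $H^j(\PP^{t-1},\mathcal H_j)=0$ for all $j\ge 0$, and the hypercohomology spectral sequence gives
\begin{equation}\label{eq: hyper}
\mathbb H^0(\mathcal N)=0\, .
\end{equation}

Now let $L^j\le N^j$ be the span of the products of $j$ of the $\omega_i$, with $L^0=F$. Then $L^\bullet$ is a subcomplex of $N^\bullet$ for every $\gamma$. The same construction yields a complex $\mathcal L$ with terms $(L^j)^*\otimes\Oa(-j)$, and a morphism $\mathcal N\to\mathcal L$ that is the identity in degree $0$. The inclusion of the term of degree $0$ gives maps
\begin{equation}\label{eq: composite}
H^0(\PP^{t-1},\Oa)\longrightarrow\mathbb H^0(\mathcal N)\longrightarrow\mathbb H^0(\mathcal L)\, .
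\end{equation}
Suppose that $\omega_1\cdots\omega_t=0$. Since $\omega_i^2=0$, it follows that $L^j=0$ for all $j\ge t$. For $1\le j\le t-1$, the sheaf $\Oa(-j)$ has no cohomology at all. Hence the composite \eqref{eq: composite} is an isomorphism, which contradicts \eqref{eq: hyper}.
\end{proof}

\subsection{A top-order difference}

\begin{theorem}\label{thm: two}
Every $9$-stable system $Q$ over $\F_2$ has at least $2^{n-3s}$ non-singular zeros.
\end{theorem}

\begin{proof}
First, $B$ is $8$-stable. Indeed, if $B_\lambda(U,U)=0$ for all $\lambda\in X$, then these $Q_\lambda$ are linear on $U$. They all vanish on a subspace of codimension at most $\dim X$ in $U$, and so $\codim U+\dim X\ge9\dim X$.

Choose a basis $e_1,\dots,e_n$ of $V$, and let $Q_1,\dots,Q_s$ and $B_1,\dots,B_s$ be the forms attached to a basis of $\Lambda$. We work in the exterior algebra
\[ \bar k[x_1,\dots,x_n,y_1,\dots,y_n]/(x_1^2,\dots,x_n^2,y_1^2,\dots,y_n^2)\, . \]
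For $\lambda,\mu\in\bar\Lambda$, the element $Q_\lambda(x)+B_\mu(x,y)$ has the alternating matrix
\[ \begin{pmatrix}B_\lambda&B_\mu\\ B_\mu&0\end{pmatrix}\, . \]
Let $W$ be the radical of $B_\mu$ and let $m=\rk(\mu)$. Row and column operations show that this matrix has rank $2m+\rk_W(\lambda)$.

We apply Lemma~\ref{lem: dimension}(i) twice. The $\mu$ of rank $m$ form a set of dimension at most $m/4$. For each of them, the $\lambda$ with $\rk_W(\lambda)\le4j-2m$ form a set of dimension at most $j-m/4$, which is empty if $2m>4j$. Therefore the pairs $(\lambda,\mu)$ for which the matrix has rank at most $4j$ form a set of dimension at most $j$. By Lemma~\ref{lem: exterior}, with $t=2s$,
\begin{equation}\label{eq: product}
Q_1(x)\cdots Q_s(x)\,B_1(x,y)\cdots B_s(x,y)\ne0
\end{equation}
in the exterior algebra.

For a set $J$ of $s$ indices, the coefficient of $\prod_{l\in J}y_l$ in $B_1(x,y)\cdots B_s(x,y)$ is the permanent of the matrix $(B_i(x,e_l))_{i\le s,\,l\in J}$. In characteristic $2$ this is its determinant, say $h_J(x)$. By \eqref{eq: product}, there are $J$ and a set $I=\{i_1,\dots,i_{3s}\}$ of $3s$ indices such that the monomial $\prod_{i\in I}x_i$ occurs in the polynomial $h_JQ_1\cdots Q_s$.

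Consider the map
\[ \varphi\colon V\to\F_2\, ,\qquad \varphi(x)=h_J(x)\prod_{i=1}^s\big(1+Q_i(x)\big)\, . \]
It is polynomial of degree at most $3s$, so its differences of order $3s$ do not depend on the base point. The difference in the directions $e_i$, $i\in I$, kills every monomial of degree at most $3s$ other than $\prod_{i\in I}x_i$. Hence
\[ \Delta_{e_{i_1}}\cdots\Delta_{e_{i_{3s}}}\varphi(x)=1\qquad\text{for all }x\in V\, . \]
Consequently, $\varphi$ takes the value $1$ on each of the $2^{n-3s}$ cosets of $\langle e_i\mid i\in I\rangle$. If $\varphi(x)=1$, then all the $Q_i$ vanish at $x$ and $h_J(x)\ne0$, so that $x$ is a non-singular zero.
\end{proof}

\section{Polynomial maps}\label{sec: polynomial}

We now pass to profinite groups. Throughout, $\vol$ denotes the normalised Haar measure.

\subsection{Choosing an open subgroup}

Let $\oo$ be the valuation ring of a $p$-adic field, with uniformiser $\pi$ and residue field $k=\F_q$. For an $\oo$-module $A$, a \emph{quadratic map} $Q\colon\oo^n\to A$ is a map of the form
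\[ Q(x)=\sum_{i\le j}x_ix_j\,a_{ij}\, ,\qquad a_{ij}\in A\, . \]
Its second difference $B(x,y)=Q(x+y)-Q(x)-Q(y)$ is $\oo$-bilinear.

\begin{proposition}\label{prop: measure}
Suppose that $q=2$ or that $q$ is odd. Let $A$ be a finite $\oo$-module generated by $r\ge1$ elements, and let $Q\colon\oo^n\to A$ be a quadratic map. Then
\[ \vol\big(Q^{-1}(0)\big)\ge|A|^{-C(q,r)}\, . \]
\end{proposition}

\begin{proof}
Write $C=C(q,r)$. Consider the pairs $(M,D)$, where $M\le\oo^n$ is an open submodule, $D\le A$ is a submodule, and $Q(M)\subseteq D$. Choose one for which $\vol(M)\,|D|^{-C}$ is largest. This is possible because the pair $(\oo^n,A)$ gives the value $|A|^{-C}$, and only finitely many pairs do at least as well. Thus
\begin{equation}\label{eq: potential}
\vol(M)\,|D|^{-C}\ge|A|^{-C}\, .
\end{equation}
If $D=0$ there is nothing more to prove, so assume that $D\ne0$.

Let $V=M/\pi M$, and let $\Lambda$ be the dual of the $k$-vector space $D/\pi D$. Its dimension $s$ satisfies $1\le s\le r$. Since $B(M,M)\subseteq D$, the map $Q$ induces a system $Q_\lambda=\lambda\circ Q$ on $V$.

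This system is $C$-stable. Indeed, suppose that $Q_\lambda$ vanishes on $U\le V$ for all $\lambda\in X\le\Lambda$. Let $M_1\le M$ be the preimage of $U$, and let $D_1\le D$ be the common kernel of the elements of $X$. Then $Q(M_1)\subseteq D_1$, and
\[ \vol(M_1)\,|D_1|^{-C}=q^{\,C\dim X-\codim U}\,\vol(M)\,|D|^{-C}\, , \]
so that \eqref{eq: stable} follows from the choice of $(M,D)$. By Theorems~\ref{thm: odd} and~\ref{thm: two}, the non-singular zeros make up a proportion at least $q^{-Cs}$ of $V$.

\smallskip

Let $\Omega\subseteq M$ be a coset of $\pi M$ that corresponds to a non-singular zero. For $j\ge1$, put
\[ \Omega_j=\{x\in\Omega\mid Q(x)\in\pi^jD\}\, . \]
Then $\Omega_1=\Omega$, and $\Omega_j$ is a union of cosets of $\pi^jM$. For $x\in\Omega_j$ and $y\in M$, we have
\[ Q(x+\pi^jy)\equiv Q(x)+\pi^jB(x,y)\pmod{\pi^{j+1}D}\, . \]
By non-singularity, $B(x,\cdot)$ maps $M$ onto $D/\pi D$. Hence $y\mapsto\pi^jB(x,y)$ is a homomorphism from $M$ onto $\pi^jD/\pi^{j+1}D$, and so
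\[ \vol(\Omega_{j+1})=\vol(\Omega_j)\,|\pi^jD:\pi^{j+1}D|^{-1}\, . \]
As $\pi^jD=0$ for large $j$, the zeros of $Q$ in $\Omega$ have measure $\vol(\Omega)\,|\pi D|^{-1}$.

Summing over $\Omega$, and using that $|D|=q^s|\pi D|$ and $C\ge1$, we obtain
\[ \vol\big(Q^{-1}(0)\big)\ge\vol(M)\,q^{-Cs}\,|\pi D|^{-1}\ge\vol(M)\,|D|^{-C}\, . \]
The result now follows from \eqref{eq: potential}.
\end{proof}

\subsection{Maps of degree two}

\begin{proof}[Proof of Theorem~\ref{thm: fibres}]
A continuous map from $G$ to a finite set factors through a finite quotient, so we may assume that $G$ is finite. After translations in $G$ and $A$, we may also assume that $f(0)=0$ and that the fibre is $f^{-1}(0)$.

Since second differences do not depend on the base point, the symmetric map $b(x,y)=f(x+y)-f(x)-f(y)$ is bi-additive. It follows that $x\mapsto f(x)-f(-x)$ is a homomorphism. Its kernel $H$ has index at most $|A|$. For $x\in H$, expanding $f(x-x)=0$ gives $b(x,x)=2f(x)$, and then $f(mx)=m^2f(x)$ for all $m\in\Z$. If $h_1,\dots,h_n$ generate $H$, we therefore have
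\[ f\Big(\sum_ix_ih_i\Big)=\sum_ix_i^2f(h_i)+\sum_{i<j}x_ix_j\,b(h_i,h_j)\qquad\text{for all }x\in\Z^n\, . \]
The right-hand side defines a quadratic map $Q\colon\Z_p^n\to A$. Counting the solutions $x$ modulo $|H||A|$, we see that the proportion of zeros of $f$ in $H$ is $\vol(Q^{-1}(0))$. By Proposition~\ref{prop: measure}, this is at least $|A|^{-C(p,r)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}\label{sec: final}

It remains to compare Proposition~\ref{prop: measure} with the upper bound that is forced by the absence of non-trivial zeros.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Assume first that $K=\Q_2$ or that $p$ is odd, and let $C=C(q,r)$. Let $Q=(Q_1,\dots,Q_r)$ be quadratic forms in $n$ variables over $K$ with only the trivial common zero. After scaling, their coefficients lie in the valuation ring $\oo$.

The set $\oo^n\setminus\pi\oo^n$ is compact, and $Q$ does not vanish on it. Hence there is an integer $c\ge0$ such that $Q(x)\notin\pi^{c+1}\oo^r$ for every $x$ in this set. By homogeneity, for all $N\ge1$ and $x\in\oo^n$,
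\[ Q(x)\in\pi^{2N+c}\oo^r\quad\Longrightarrow\quad x\in\pi^N\oo^n\, . \]
Applying Proposition~\ref{prop: measure} with $A=(\oo/\pi^{2N+c}\oo)^r$, we get
\[ q^{-Nn}\ge q^{-Cr(2N+c)}\, . \]
Letting $N$ tend to infinity gives $n\le2Cr$. In view of \eqref{eq: constant}, this proves (ii), and it proves (i) for $K=\Q_2$.

Finally, let $K$ be an extension of $\Q_2$ of degree $d$. In coordinates over $\Q_2$, a system of $r$ quadratic forms in $n$ variables over $K$ becomes a system of $dr$ quadratic forms in $dn$ variables over $\Q_2$, with the same zeros. If the only zero is the trivial one, then $dn\le18dr$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: rational}]
We have $n>4r+40r\log_3(5r)>18r$, so $X$ has a point over every $\Q_p$ by Theorem~\ref{thm: main}. It has a real point by assumption, and $n\ge9r$. The Hasse principle of \cite{RM} now yields a rational point.
\end{proof}

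\end{document}
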